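\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\WF}{WF}

\title{Fermi acceleration for Anosov geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a particle on a closed manifold $M$ whose metric or potential varies periodically in time, an orbit is called escaping if its energy tends to infinity. When the metrics have negative curvature and are not all homothetic, we prove that the proportion of escaping orbits tends to $1$ at high energy, and that the speed of almost every escaping orbit is $t^{1+o(1)}$. For a fixed Anosov metric and a time-periodic potential, which is Mather's acceleration problem, we prove the same result with speed $t^{1/5+o(1)}$ if $\dim M\geq 6$, and we show that the escaping set has measure zero if $\dim M\leq 5$. These statements hold for every potential whose force depends on time.
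\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a question which goes back to Fermi \cite{Fe}: can a periodic forcing give unbounded energy to a typical particle? For perturbations of geodesic flows, orbits of unbounded energy were found by Mather, and then in \cite{BoTr,DLS1,DLS2,GeTu,GiLl}. These constructions do not say whether a typical orbit behaves in this way. We answer the question when the geodesic flow is Anosov, for periodic variations of the metric, of the magnetic potential and of the scalar potential. The answer depends only on the dimension and on which of the three is varied. The method comes from inverse problems: we use the microlocal description of the resolvent of the flow at the spectral parameter $0$, on which Guillarmou \cite{Gu2} based his work on lens rigidity.

\subsection{Negative curvature}
Let $M$ be a closed connected manifold of dimension $n\geq 2$ and let $\T=\rr/\mathbb Z$. We consider the Hamiltonian
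\begin{equation}\label{ham}
H(t,x,p)=\tfrac12|p-\alpha_t|^2_{g_t}+V_t(x),\qquad t\in\T,\quad (x,p)\in T^*M,
\end{equation}
where the metric $g_t$, the $1$-form $\alpha_t$ and the function $V_t$ are smooth in all variables. Orbits exist for all times, since $|\pl_tH|\leq C(1+|H|)$. The \emph{escaping set} is
\[\mc E:=\{(x(0),p(0))\in T^*M;\ |\dot x(t)|\to\infty \text{ as } t\to+\infty\}.\]
We write $\Vol$ for the Liouville measure and $A_R:=\{(x,p);\ R\leq |p|_{g_0}\leq 2R\}$. Two metrics are \emph{homothetic} if one is isometric to a constant multiple of the other.

The first result is for free motion in a varying metric. It is a consequence of Theorem~\ref{main} below.

\begin{theo}\label{metric}
Let $H=\frac12|p|_{g_t}^2$, where the metrics $g_t$ have negative curvature and are not all homothetic. For each $\kappa<n-1$ there is $C>0$ such that
\begin{equation}\label{most}
\Vol(A_R\setminus\mc E)\leq CR^{-\kappa}\Vol(A_R),\qquad R\geq 1,
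\end{equation}
and almost every escaping orbit satisfies $|\dot x(t)|=t^{1+o(1)}$ as $t\to+\infty$.
\end{theo}

For a potential, there is a critical dimension.

\begin{theo}\label{potential}
Let $H=\frac12|p|_{g}^2+V_t(x)$, where $g$ has negative curvature and $dV_t\neq dV_0$ for some $t$.\\
1) If $n\geq 6$, then \eqref{most} holds for each $\kappa<n-5$, and almost every escaping orbit satisfies $|\dot x(t)|=t^{1/5+o(1)}$.\\
2) If $n\leq 5$, then $\Vol(\mc E)=0$. Moreover there is $R_0$ such that almost every orbit satisfies $\liminf_{t\to+\infty}|\dot x(t)|\leq R_0$.
\end{theo}

The size of the escaping set is one of the basic questions about Fermi acceleration, see the survey of Dolgopyat \cite{Do2}. The closest earlier results are the following.\\
1) Mather showed in unpublished work that $\mc E\neq\emptyset$ for a generic metric and a generic periodic potential on the $2$-torus. Proofs and extensions to other manifolds are due to Bolotin--Treschev \cite{BoTr}, Delshams--de la Llave--Seara \cite{DLS1,DLS2} and Gidea--de la Llave \cite{GiLl}.\\
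2) Gelfreich--Turaev \cite{GeTu} treated general slowly varying Hamiltonians, including varying metrics. They obtain escaping orbits from two hyperbolic periodic orbits with heteroclinic connections, under a condition on their actions. As in 1), these orbits follow prescribed itineraries, and no lower bound on their measure is obtained.\\
3) Escaping sets of positive measure are known in models with impacts, where they are produced by a resonance or by a discontinuity; see \cite{Do2} and Zhou \cite{Zh}.\\
4) Ott \cite{Ot} and Jarzynski \cite{Ja} argued formally that the energy of a slowly driven chaotic system diffuses. Loskutov--Ryabov--Akinshin \cite{LRA} conjectured, for billiards, that chaos in the frozen system suffices for Fermi acceleration.\\
5) In random force fields on $\rr^n$, $n\geq4$, Dolgopyat--Koralov \cite{DoKo} proved acceleration at the rate $t^{1/3}$. For random potentials, the rate $t^{1/5}$ was derived formally in \cite{ABLP}, and proved for a Markov chain model with $n>5$ in \cite{SoDB}.

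Theorem \ref{metric} thus proves the analogue of the conjecture in 4) for negatively curved manifolds, in its measure theoretic form. Theorem \ref{potential} settles, in negative curvature, whether Mather's orbits can fill a set of positive measure. We know of no earlier result of either kind for these systems.

\subsection{More general results}
A metric is \emph{Anosov} if its geodesic flow is an Anosov flow; this is the case in negative curvature. Each non-trivial free homotopy class then contains a unique closed geodesic, and the lengths of these geodesics form the \emph{marked length spectrum}. We assume from now on that all the $g_t$ are Anosov. The system \eqref{ham} is said to have \emph{order} $m\in\{0,1,2\}$ in the following cases:
\begin{itemize}
\item $m=2$: the marked length spectra of the $g_t$ are not all proportional;
\item $m=1$: $g_t=g_0$ for all $t$, and $\alpha_t-\alpha_0$ is not exact for some $t$;
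\item $m=0$: $g_t=g_0$ and $\alpha_t=\alpha_0$ for all $t$, and $dV_t\neq dV_0$ for some $t$.
\end{itemize}

\begin{theo}\label{main}
Assume that \eqref{ham} has order $m$, and let $q:=5-2m$. There is $R_0>0$ such that the following holds.\\
1) If $n>q$, then \eqref{most} holds for each $\kappa<n-q$. Almost every orbit satisfies either $\liminf_{t\to+\infty}|\dot x(t)|\leq R_0$, or
\begin{equation}\label{rate}
\lim_{t\to+\infty}\frac{\log|\dot x(t)|}{\log t}=\frac1q .
\end{equation}
2) If $n\leq q$, then almost every orbit satisfies $\liminf_{t\to+\infty}|\dot x(t)|\leq R_0$.
\end{theo}

A varying metric therefore accelerates most fast particles in all dimensions. A varying magnetic potential does so exactly when $n\geq4$, and a varying scalar potential exactly when $n\geq 6$.

\subsection{Resolvent, correctors and X-ray transform}
Let $\rho$ be the logarithm of a suitably normalized speed. To leading order, $\dot\rho$ is a multiple of a function $\beta_t$ of mean zero on the sphere bundle. Formal averaging suggests that $\rho$ behaves like the diffusion with generator
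\begin{equation}\label{generator}
\mc A=\bar\sigma\, e^{-q\rho}\big(\pl_\rho^2+(n-q)\pl_\rho\big)
\end{equation}
for some $\bar\sigma\geq0$. If $\bar\sigma>0$, this diffusion is transient exactly when $n>q$. To justify the averaging one would like to solve $-Xw=\beta_t$, where $X$ is the geodesic vector field. But a continuous solution exists only when there is no diffusion.

We borrow from \cite{Gu2}, and from its companion \cite{Gu1} on closed manifolds, the idea of working with the distributional solutions $R_\pm\beta_t$ given by the forward and backward resolvents at $0$. Their wavefront sets lie in two disjoint bundles $E_s^*$ and $E_u^*$. We use this twice.

First, $\bar\sigma$ is a time average of the quadratic form of $\Pi=R_+-R_-$, the normal operator of the X-ray transform, evaluated on $\beta_t$. If $\bar\sigma=0$, then $R_+\beta_t=R_-\beta_t$ is smooth, and injectivity of the X-ray transform rules this out. This is why no genericity assumption is needed.

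Second, we show that the law of the particle stays microlocally regular near $E_s^*$, uniformly for all positive times (Proposition \ref{pairing}). It can therefore be paired with $R_+\beta_t$, and with every distribution obtained from $R_+\beta_t$ by differentiating and applying $R_+$ again. We can then run a Lyapunov function argument over infinite time, with a Lyapunov function which is only a distribution. No rate of mixing is used.

\subsection{Comments}
1) The definition of order excludes only forcings which can be simplified by a change of variables. If $g_t=g_0$ and $\alpha_t=\alpha_0+d\phi_t$, the system is equivalent to the one with data $(g_0,\alpha_0,V_t+\pl_t\phi_t)$. If only $V_t$ varies and $dV_t=dV_0$, the motion is autonomous. In negative curvature, proportional marked length spectra force the $g_t$ to be homothetic \cite{GuKa,CrSh}. This is also true for Anosov surfaces \cite{PSU}, so Theorem \ref{metric} holds for them too.

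2) Several tools are classical. Correctors were introduced in stochastic averaging, see \cite{PSV}. The test functions in Section \ref{sec:final} are those of Lamperti's criteria \cite{La}. Lemma \ref{plaques} is a version of the distortion estimates of Pesin--Sinai \cite{PeSi} and of Dolgopyat's standard pairs.

3) Diffusion limits for slow variables driven by a hyperbolic system are proved in \cite{Do1} and, for weakly coupled geodesic flows, in \cite{DoLi}. Chernov--Dolgopyat \cite{ChDo} used such a limit to prove recurrence for the Galton board. Anisotropic spaces were applied to forced geodesic flows by Chaubet--Han-Kwan--Rivi\`ere \cite{CHR}, in the case of an exponentially decaying self-consistent force.

4) We do not prove convergence in law to the diffusion \eqref{generator}. We say nothing about the motion at low energy, where there may be invariant tori. Billiards with moving walls are not covered.

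\section{Geometric setting and dynamical properties}

\subsection{The adiabatic invariant}
Let $\mc S:=(T^*M\setminus0)/\rr_+$. It is a closed connected manifold of dimension $2n-1$, which we identify with the unit sphere bundle of any $g_t$. Write $p=a\omega$ with $a>0$ and $|\omega|_{g_0}=1$, and let $z\in\mc S$ be the class of $(x,\omega)$. The Liouville measure is $a^{n-1}da\,d\nu_*(z)$ for a smooth measure $\nu_*$, and
\[H=\tfrac12a^2Q_2+aQ_1+Q_0,\qquad Q_2=|\omega|_{g_t}^2,\]
where the $Q_j$ are smooth in $(t,z)$. For large $\mathrm v$, the equation $H=\mathrm v^2/2$ has one positive root $a$. The quotient $a/\mathrm v$ is smooth in $(t,1/\mathrm v,z)$ up to $1/\mathrm v=0$, where it equals $Q_2^{-1/2}$. Hence
\[\Omega(t,E):=\Vol\{H(t,\cdot)\leq E\}=\frac1n\int_{\mc S}a^n\,d\nu_*,\qquad E=\mathrm v^2/2,\]
is $\mathrm v^n$ times a positive smooth function of $(t,1/\mathrm v)$. We set
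\[r:=\Omega(t,H)^{1/n},\qquad \rho:=\log r,\qquad \eps:=1/r=e^{-\rho}.\]
For some $\rho_*\geq1$, $(\rho,z)$ are time dependent coordinates on $\{\rho\geq\rho_*\}$.

A \emph{smooth coefficient} will mean a smooth function of $(t,\eps,z)\in\T\times[0,e^{-\rho_*}]\times\mc S$. By the implicit function theorem, $\mathrm v/r$ and $a/r$ are positive smooth coefficients, and $\mathrm v/r=c(t)+O(\eps)$ for some $c(t)>0$. In particular $|\dot x|$ and $|p|_{g_0}$ are comparable to $r$ if $\rho_*$ is large.

\begin{lemm}\label{coordinates}
1) The Liouville measure is $ne^{n\rho}d\rho\,d\nu_{t,\eps}(z)$, where $\nu_{t,\eps}$ is a probability measure whose density is a positive smooth coefficient. The measure $\nu_t:=\nu_{t,0}$ is the normalized Liouville measure of $g_t$. We write $\av G:=\int_{\mc S}G\,d\nu_{t,\eps}$.\\
2) The motion is generated by
\begin{equation}\label{Y}
\Y=\pl_t+b\,\pl_\rho+Z,\qquad Z=\eps^{-1}X_t+Z',\qquad b=\eps^{2-m}\beta .
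\end{equation}
Here $X_t$ is $c(t)$ times the geodesic vector field of $g_t$, $Z'$ is tangent to $\mc S$, and $\beta$ and the components of $Z'$ are smooth coefficients.\\
3) We have $\av\beta=0$, and $\beta_t:=\beta(t,0,\cdot)$ equals $c(t)^{m-2}(P_t-\nu_t(P_t))$. On $g_t$-unit vectors $v$, the function $P_t$ is $-\frac12\pl_tg_t(v,v)$ if $m=2$, $-\pl_t\alpha_t(v)$ if $m=1$, and $\pl_tV_t$ if $m=0$.\\
4) If $G$ is a smooth function of $(t,\rho)$ with values in $\mc D'(\mc S)$, then
\begin{equation}\label{liouville}
\av{\Y G}=\pl_t\av G+e^{-n\rho}\pl_\rho\big(e^{n\rho}\av{bG}\big).
\end{equation}
\end{lemm}

\begin{proof}
For 1), take $\nu_{t,\eps}=\frac1n\frac{\pl(a^n)}{\pl(r^n)}\nu_*$. Its mass is $1$ because $\frac1n\int a^nd\nu_*=r^n$, and at $\eps=0$ it is proportional to $Q_2^{-n/2}\nu_*$.

The part of $H$ which is homogeneous of degree $j$ in $p$ contributes to $\dot z$ a term $a^{j-1}$ times a smooth vector field. This gives the form of $Z$. Since $\rho$ is a function of $(t,H)$, and $\pl_t\Omega=-\pl_E\Omega\,\av{\pl_tH}$, we have
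\[b=\dot\rho=\frac{\pl_E\Omega}{n\Omega}\big(\pl_tH-\av{\pl_tH}\big),\qquad \frac{\pl_E\Omega}{n\Omega}=\mathrm v^{-2}(1+O(\eps)).\]
Now $\pl_tH$ is a polynomial of degree at most $m$ in $p$, whose part of degree $m$ restricts to $P_t$. This proves 2) and 3).

Finally $\Y$ is divergence free for $e^{n\rho}dt\,d\rho\,d\nu_{t,\eps}$ by Liouville's theorem. Writing $\Y G$ as a divergence and integrating over $\mc S$ gives \eqref{liouville}.
\end{proof}

\subsection{Extension of the flow to a cylinder}\label{sec:extension}
We replace the motion at low energy by one which remains fast. Fix a smooth function $\jmath:\rr\to[-1,\infty)$ with $0\leq\jmath'\leq1$ and $\jmath(s)=s$ for $s\geq0$. For a large parameter $\rho_0\geq\rho_*+1$, set
\[\hat\rho(\rho):=\rho_0+\jmath(\rho-\rho_0),\qquad G^e(t,\rho,z):=G(t,\hat\rho(\rho),z).\]
We choose $\jmath$ constant near $-\infty$, so that the derivatives of $\hat\rho$ are bounded. The vector field $\Y^e:=\pl_t+b^e\pl_\rho+Z^e$ defines a complete non-autonomous flow $\Phi_t$, starting at time $0$, on $\mc N:=\rr\times\mc S$. It agrees with the true motion as long as $\rho\geq\rho_0$, and
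\begin{equation}\label{extension}
\Y^eG^e=(\Y G)^e+(\hat\rho'-1)(b\,\pl_\rho G)^e.
\end{equation}
Along its orbits $|\dot\rho|\leq B:=1+\sup|b|$.

The initial distribution will be the probability measure
\[\mu_0:=C_D\exp\big(-D\sqrt{1+(\rho-\bar\rho)^2}\,\big)\,d\rho\,d\nu_*(z),\qquad D>0,\ \bar\rho\in\rr.\]
A \emph{killing rate} is a smooth function $k(t,\rho)\geq0$ on $[0,\infty)\times[\rho_*,\infty)$ which is bounded with all its derivatives. Given one, we define
\[\mu_t:=(\Phi_t)_*\big(e^{-\int_0^tk^e(s,\rho(s))ds}\mu_0\big),\qquad \E_t[F]:=\int_{\mc N}F^e\,d\mu_t .\]
The measure $\mu_t$ is smooth and has mass at most $1$. A constant is called \emph{uniform} if it does not depend on $t$, $\bar\rho$ and $\rho_0$, and depends on $k$ only through bounds for finitely many derivatives. It may depend on $D$.

\subsection{Unstable manifolds}
Let $\varphi^t_\tau$ be the flow of $X_t$ at time $\tau$, and let $T\mc S=\rr X_t\oplus E_s^t\oplus E_u^t$ be its Anosov splitting. The splitting is continuous in $(t,z)$ and the hyperbolicity constants can be chosen independent of $t$. On $\mc N$, which we equip with a product metric, we put $E_{cs}^t:=E_s^t\oplus\rr X_t\oplus\rr\pl_\rho$.

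Cover $\mc N$ by charts $U_i$ with bounded overlap, and take a subordinate partition of unity $\chi_i\in C_c^\infty(U_i)$. We use finitely many pairs $(U_i,\chi_i)$ up to translation in $\rho$. We take the charts small, with coordinates $(y,y')\in\rr^{n-1}\times\rr^{n+1}$ such that the tangent spaces of each \emph{plaque} $W=\{y'=\mathrm{const}\}$ are graphs of linear maps $E_u^0\to E_{cs}^0$ of norm at most $1/2$. By Fubini's theorem, $\mu_0|_{U_i}=\int m_W\,dy'$ for smooth measures $m_W$ on the plaques. Let
\[W_t:=\Phi_t(W),\qquad m_{W,t}:=(\Phi_t)_*\big(e^{-\int_0^tk^eds}m_W\big).\]

\begin{lemm}\label{plaques}
There is $\Lambda>0$ such that, for each $N$ and all sufficiently large $\rho_0$, the following holds for all $t\geq0$ at each point of $\Phi_t(W\cap\supp\chi_i)$.\\
1) The tangent space of $W_t$ is the graph of a linear map $E_u^t\to E_{cs}^t$ of norm at most $\Lambda$.\\
2) Near this point, $W_t$ has a parametrization whose differential is uniformly injective and whose derivatives of order at most $N+1$ are uniformly bounded. In this parametrization, the derivatives of order $1,\dots,N$ of $\chi_i\circ\Phi_t^{-1}$, and of the logarithm of the density of $m_{W,t}$, are uniformly bounded.
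\end{lemm}

\begin{proof}
Fix $(t',\rho')$ and $T>0$, and let $\eps':=\eps^e(\rho')\leq e^{1-\rho_0}$. For $|\rho-\rho'|\leq1$ and $|t-t'|\leq T\eps'$, \eqref{Y} gives
\[\eps'(b^e\pl_\rho+Z^e)=(\eps'/\eps^e)X_{t'}+O(\eps')\]
in every $C^j$ norm. So for $0\leq\tau\leq T$ the flow from time $t'$ to time $t'+\tau\eps'$ is, on $\{|\rho-\rho'|\leq1/2\}$, within $O(\eps')$ in $C^{N+1}$ of the frozen map
\[\Psi_\tau(\rho,z):=\big(\rho,\varphi^{t'}_{\tau\eps'/\eps^e(\rho)}(z)\big).\]
At $\rho=\rho'$, the map $d\Psi_\tau$ sends $\pl_\rho$ to $\pl_\rho+\tau\hat\rho'X_{t'}$ and preserves the splitting $E_u^{t'}\oplus E_{cs}^{t'}$. Its two blocks satisfy $\|A_u^{-1}\|\leq C_0e^{-\tau/C_0}$ and $\|A_{cs}\|\leq C_0(1+\tau)$. We fix $T$ so large that, for $\tau=T$,
\begin{equation}\label{domination}
\|A_u^{-1}\|\leq\tfrac14,\qquad \|A_u^{-1}\|\,\|A_{cs}\|\leq\tfrac14 .
\end{equation}

Follow the orbit of a point of $W\cap\supp\chi_i$ at the times $t_0=0$, $t_{j+1}=t_j+T\eps^e(\rho(t_j))$. These tend to infinity because $\dot\rho$ is bounded. At the point reached at time $t_j$, take exponential coordinates $(y,y')$ which are orthonormal on $E_u^{t_j}$ and on $E_{cs}^{t_j}$, and dilate them by a factor $1/\delta$. On the product of the unit balls, the flow from $t_j$ to $t_{j+1}$ takes the form
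\[(y,y')\mapsto(A_uy,A_{cs}y')+P(y,y'),\qquad P(0)=0,\]
with blocks which are bounded in terms of $T$ and satisfy \eqref{domination}. The derivatives of $P$ of order $2,\dots,N+1$ are $O(\delta)$. Moreover $dP(0)\to0$ as $\rho_0\to\infty$, by the comparison with $\Psi_T$ and the uniform continuity of the splitting. Given $\eta>0$, we can thus arrange that $\|P\|_{C^{N+1}}\leq\eta$ for all $j$ and all orbits. Below, the constants in $O(\eta)$ depend only on $N$ and $T$.

Call a graph $y'=\Gamma(y)$ over the unit ball \emph{good} if $\Gamma(0)=0$ and $\|d^l\Gamma\|\leq1$ for $1\leq l\leq N+1$. For small $\delta$, the plaque $W$ contains a good graph at time $t_0$. If $\Gamma$ is good and $\eta$ is small, the map $y\mapsto A_uy+P_u(y,\Gamma(y))$ has an inverse $h$ on the unit ball, with $h=A_u^{-1}+O(\eta)$ in $C^{N+1}$. The image of the graph of $\Gamma$ then contains the graph of
\[\tilde\Gamma=A_{cs}\,\Gamma\circ h+P_{cs}(h,\Gamma\circ h).\]
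By the chain rule and \eqref{domination},
\[\|d^l\tilde\Gamma\|\leq\|A_{cs}\|\,\|A_u^{-1}\|^l+O(\eta)\leq1,\qquad 1\leq l\leq N+1.\]
So $\tilde\Gamma$ is good, and by induction each $W_{t_j}$ contains a good graph.

Write $m_{W,t_j}=e^{\psi_j(y)}dy$ on this graph, and set $[\psi]:=\max_{1\leq l\leq N}\sup\|d^l\psi\|$. For small $\eta$ the chain rule gives $[\psi\circ h]\leq\frac12[\psi]$ for every function $\psi$. We have
\[\psi_{j+1}=\psi_j\circ h+\log|\det dh|-\Big(\int_{t_j}^{t_{j+1}}k^e\,ds\Big)\circ h,\]
hence $[\psi_{j+1}]\leq\frac12[\psi_j]+C$ with $C$ uniform. Since $[\psi_0]$ is uniformly bounded, so is $[\psi_j]$. In the same way $[\chi_i\circ\Phi_{t_j}^{-1}]$ is uniformly bounded.

Finally let $t_j\leq t<t_{j+1}$. The flow from $t_j$ to $t$ and its inverse are bounded in $C^{N+1}$, which gives 2). Its differential is close to the block diagonal map $d\Psi_\tau$ for some $\tau\leq T$. This gives 1), with $\Lambda$ depending only on $T$ and $C_0$.
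\end{proof}

\section{Resolvent and transported measures}

\subsection{Microlocal material}
As in \cite{Gu2}, let $E_s^*(t)$ and $E_u^*(t)$ be the annihilators in $T^*\mc S$ of $E_s^t\oplus\rr X_t$ and $E_u^t\oplus\rr X_t$. They are invariant under the lifted flow, they meet only along the zero section, and their sum is the annihilator of $X_t$.

\begin{defi}
A family $(u(t))_{t\in\T}$ in $\mc D'(\mc S)$ is \emph{controlled} if it is bounded in some Sobolev space $H^{-s}(\mc S)$ and has the following property: for each $t_0\in\T$, each $N$, and each pseudo-differential operator $A$ of order $0$ with $\WF(A)\cap E_s^*(t_0)=\emptyset$, the family $Au(t)$ is bounded in $H^N(\mc S)$ for $t$ near $t_0$. We denote by $\mc K^j$ the space of families which are $j$ times differentiable in $\mc D'(\mc S)$, with controlled derivatives of order $0,\dots,j$. We set $\mc K:=\bigcap_j\mc K^j$.
\end{defi}

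The space $\mc K$ contains $C^\infty(\T\times\mc S)$. It is stable under $\pl_t$ and under differential operators on $\mc S$ which depend smoothly on $t$.

\subsection{Resolvent}
For ${\rm Re}\,\la>0$ let
\[R_+(\la)u:=\int_0^\infty e^{-\la\tau}u\circ\varphi^t_\tau\,d\tau=(\la-X_t)^{-1}u.\]
We use the following theorem of Faure--Sj\"ostrand \cite{FaSj}, in the form uniform with respect to the flow which is due to Guedes Bonthonneau \cite{GB}. See also \cite{DGRS} and \cite[Section 4.1]{CDDP}.

\begin{prop}[\cite{FaSj,GB}]\label{FS}
Fix $t_0\in\T$. There is a smooth function $\mathfrak m:T^*\mc S\setminus0\to[-1,1]$, homogeneous of degree $0$, equal to $-1$ near $E_s^*(t_0)$ and to $1$ near $E_u^*(t_0)$, with the following property. Let $\mc H^s$ be the Sobolev space of variable order $s\mathfrak m$. For each large $s$ and for $t$ near $t_0$, $R_+(\la)$ extends meromorphically to ${\rm Re}\,\la>-1$ as a bounded operator on $\mc H^s$. It inverts $\la-X_t$ with domain $\{u\in\mc H^s;\ X_tu\in\mc H^s\}$, and the extension does not depend on $s$. The poles depend continuously on $t$, with multiplicities, and $R_+(\la)$ is bounded locally uniformly in $(t,\la)$ away from them.
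\end{prop}

The flow of $X_t$ preserves $\nu_t$ and is ergodic. So $\la=0$ is a simple pole, with residue $u\mapsto\nu_t(u)$; see \cite[Section 2]{Gu1}. Let $R_t$ be the constant term of the Laurent expansion at $0$. By Cauchy's formula on a small circle, $R_t$ is bounded on $\mc H^s$ uniformly for $t$ near $t_0$. It satisfies
\begin{equation}\label{inverse}
-X_tR_tu=u-\nu_t(u),\qquad -R_tX_tu=u-\nu_t(u),\qquad \nu_t(R_tu)=0,\qquad R_t1=0,
\end{equation}
the second identity for $u$ in the domain of $X_t$.

\begin{prop}\label{closed}
If $u\in\mc K$, then $(R_tu(t))_{t\in\T}\in\mc K$.
\end{prop}

\begin{proof}
Set $w(t):=R_tu(t)$. We show by induction on $j$ that $u\in\mc K^j$ implies $w\in\mc K^j$.

Let $u$ be controlled and fix $t_0$. Since $\mathfrak m=-1$ near $E_s^*(t_0)$, for each large $s$ the family $u(t)$ is bounded in $\mc H^s$ for $t$ near $t_0$. So the same is true of $w(t)$. By compactness of $\T$, $w$ is bounded in a fixed Sobolev space. Moreover, for each $N$, it is bounded in $H^N$ microlocally near $E_u^*(t_0)$, for $t$ near $t_0$.

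Now let $(z,\xi)\notin E_s^*(t_0)$, and use the equation $-X_tw=u-\nu_t(u)$. If $\xi(X_{t_0})\neq0$, the operator $X_t$ is elliptic at $(z,\xi)$. Otherwise $\xi$ has a non-zero component in $E_u^*(t_0)$. Its orbit under the lifted flow then stays away from $E_s^*(t_0)$, and enters any conic neighborhood of $E_u^*(t_0)$ in finite time. The elliptic estimate in the first case, and propagation of singularities in the second (see \cite[Section 2]{DyZw}), bound $w(t)$ in $H^N$ microlocally near $(z,\xi)$. Both estimates are uniform for $t$ near $t_0$, as $X_t$ depends smoothly on $t$. Thus $w$ is controlled.

Assume the claim for $j$, and let $u\in\mc K^{j+1}$, so that $w\in\mc K^j$. By \eqref{inverse},
\[w(t')-w(t)=R_{t'}\big(u(t')-u(t)+(X_{t'}-X_t)w(t)\big)-(\nu_{t'}-\nu_t)(w(t)).\]
Hence the difference quotients of $w$ at $t$ are bounded in $\mc H^s$, with $\mc H^s$ the space attached to $t_0=t$. Let $w_1$ be a weak limit as $t'\to t$. With dots denoting $t$-derivatives, it satisfies $-X_tw_1=\dot u+\dot X_tw+\mathrm{const}$ and $\nu_t(w_1)=-\dot\nu_t(w)$. By \eqref{inverse} again,
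\[w_1=R_t(\dot u+\dot X_tw)-\dot\nu_t(w).\]
The limit is therefore unique, and $w$ is differentiable with $\dot w=w_1$. The right hand side is in $\mc K^j$ by the induction hypothesis, so $w\in\mc K^{j+1}$.
\end{proof}

\subsection{Pairing with the law of the particle}
For a smooth function $f$ on $\mc N$, let $|f|_N:=\sum_{l\leq N}|\nabla^lf|$, taken pointwise. The next estimate says that, against $\mu_t$, an element of $\mc K$ is no worse than a bounded function.

\begin{prop}\label{pairing}
Let $u\in\mc K$. There are $N$ and a uniform constant $C$ such that, if $\rho_0$ is large enough,
\begin{equation}\label{pair}
|\mu_t(fu(t))|\leq C\int_{\mc N}|f|_N\,d\mu_t\qquad\text{for all } t\geq0,\ f\in C_c^\infty(\mc N).
\end{equation}
\end{prop}

\begin{proof}
Choose an integer $s\geq 0$ such that $u$ is bounded in $H^{-s}$, and let $N:=s+n$. We view covectors on $\mc S$ as covectors on $\mc N$ which vanish on $\pl_\rho$. A non-zero $\xi\in E_s^*(t)$ vanishes on $E_{cs}^t$ but not on $E_u^t$. So it does not vanish on any plane as in 1) of Lemma \ref{plaques}.

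By compactness of $\T\times\mc S$ and a partition of unity, we may assume that $t$ modulo $1$ lies in a small interval, and that the projection of $\supp f$ to $\mc S$ lies in a small compact subset of a chart. We take $\tilde\chi\in C^\infty(\mc S)$ equal to $1$ near this subset and with slightly larger support. If these sets are small enough, there is an open cone $\mc C\subset\rr^{2n-1}$ with two properties:\\
a) $\mc C$ contains the non-zero covectors of $E_s^*(t)$ over $\supp\tilde\chi$ in a smaller closed cone;\\
b) the restriction of any $\xi\in\mc C$ to any plane as in 1) of Lemma \ref{plaques}, over $\supp\tilde\chi$, has norm at least $c|\xi|$.

Let $\hat u$ be the Fourier transform of $\tilde\chi u(t)$, and let $I(\xi):=\int e^{i\xi\cdot z}f\,d\mu_t$. Then
\[\mu_t(fu(t))=(2\pi)^{1-2n}\int\hat u(\xi)I(\xi)\,d\xi .\]
Since $u$ is controlled, a) and the Cauchy--Schwarz inequality give
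\[\int_{\rr^{2n-1}\setminus\mc C}|\hat u|\,d\xi\leq C,\qquad \int_{\rr^{2n-1}}|\hat u|\,(1+|\xi|)^{-N}d\xi\leq C.\]
Clearly $|I(\xi)|\leq\int|f|\,d\mu_t$. It remains to show that $|I(\xi)|\leq C|\xi|^{-N}\int|f|_N\,d\mu_t$ for $\xi\in\mc C$. We have
\[I(\xi)=\sum_i\int\Big(\int_{W_t}e^{i\xi\cdot z}f\,(\chi_i\circ\Phi_t^{-1})\,dm_{W,t}\Big)dy',\]
where $W$ runs over the plaques of $U_i$. The inner integrand is compactly supported in $W_t$. On its support the gradient $v$ of $\xi\cdot z$ along $W_t$ satisfies $|v|\geq c|\xi|$, by b). We integrate by parts $N$ times with the vector field $v/|v|^2$. By 2) of Lemma \ref{plaques}, the inner integral is at most $C|\xi|^{-N}\int_{W_t}|f|_N\,dm_{W,t}$. Since the $U_i$ have bounded overlap, $\sum_i\int m_{W,t}\,dy'\leq C\mu_t$, and the bound follows.
\end{proof}

By cutting off in $\rho$, the pairing and the estimate \eqref{pair} extend to every smooth $f$ such that $|f|_N$ is $\mu_t$-integrable.

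\section{The operator $\Pi$ and the diffusion coefficient}

Fix $t$. Let $R_+:=R_t$, and let $R_-$ be the constant term at $\la=0$ of $-\int_0^\infty e^{-\la\tau}(\varphi^t_{-\tau})^*d\tau$. For smooth $f$ with $\nu_t(f)=0$, the results above applied to $\pm X_t$ give
\[-X_tR_\pm f=f,\qquad \WF(R_+f)\subset E_s^*(t),\qquad \WF(R_-f)\subset E_u^*(t).\]
Let $\Pi:=R_+-R_-$. The following lemma is from \cite{Gu1}, and its version for trapped flows is the Livsic theorem of \cite{Gu2}. We include the short proof.

\begin{lemm}\label{livsic}
Let $f\in C^\infty(\mc S)$ be real valued with $\nu_t(f)=0$. Then $\nu_t(f\,\Pi f)=2\nu_t(fR_+f)\geq0$. If this number is $0$, then $f=X_tw$ for some $w\in C^\infty(\mc S)$.
\end{lemm}

\begin{proof}
The invariance of $\nu_t$ gives $R_-^*=-R_+$. So $\Pi$ is symmetric and the first identity holds. For $\la>0$, $X_t$ being skew-adjoint on $L^2(\nu_t)$, we have
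\[\nu_t(fR_+(\la)f)=\la\|R_+(\la)f\|_{L^2(\nu_t)}^2\geq0,\]
and we let $\la\to0$. If $\nu_t(f\,\Pi f)=0$, the Cauchy--Schwarz inequality for this non-negative form shows that $\Pi f$ annihilates all smooth functions of mean zero. As $\Pi f$ has mean zero, it vanishes. Then $R_+f=R_-f$ has its wavefront set in both $E_s^*(t)$ and $E_u^*(t)$, so it is smooth.
\end{proof}

We define
\[\sigma(t):=\nu_t(\beta_tR_t\beta_t)\geq0,\qquad\bar\sigma:=\int_0^1\sigma(t)\,dt.\]
The function $\sigma$ is smooth by Proposition \ref{closed}.

\begin{prop}\label{positive}
If \eqref{ham} has order $m\in\{0,1,2\}$, then $\bar\sigma>0$.
\end{prop}

\begin{proof}
Suppose that $\bar\sigma=0$. Then $\sigma$ vanishes identically. By Lemmas \ref{livsic} and \ref{coordinates}, for every $t$ the function $P_t-\nu_t(P_t)$ integrates to $0$ along all closed geodesics of $g_t$.

If $m=2$, let $\ell_t$ be the length of the closed $g_t$-geodesic $\gamma_t$ in a given free homotopy class. It is smooth in $t$ since $\gamma_t$ is non-degenerate. The first variation formula gives $\pl_t\ell_t=-\int_{\gamma_t}P_t=-\nu_t(P_t)\ell_t$. So $\ell_t/\ell_0$ does not depend on the class, which is a contradiction.

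For the other two cases we use the theorem of Dairbekov--Sharafutdinov \cite{DaSh}: on an Anosov manifold, a smooth function whose integrals over all closed geodesics vanish is zero, and a smooth $1$-form with this property is exact. If $m=1$, then $\nu_t(P_t)=0$ because $P_t$ is odd. So $\pl_t\alpha_t$ is exact for all $t$, and so is $\alpha_t-\alpha_0$. If $m=0$, then $\pl_tV_t$ is constant on $M$ for all $t$. Both conclusions contradict the definition of order.
\end{proof}

\section{Correctors and the averaged equation}

\subsection{Correctors}
For a positive function $w(\rho)$, let $S(w)$ be the space of smooth functions $f(t,\rho)$ on $[0,\infty)\times[\rho_*,\infty)$ whose derivatives of all orders $\geq 0$ are $O(w)$. Let $\mc K(w)$ be the space of finite sums of terms
\begin{equation}\label{term}
f(t,\rho)\,c(t,\eps,z)\,u(t,z),\qquad f\in S(w),\quad c\text{ a smooth coefficient},\quad u\in\mc K.
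\end{equation}
We record three properties of these spaces.
\begin{itemize}
\item The mean $\av{cu}$ is a smooth coefficient independent of $z$. So $G\in\mc K(w)$ implies $\av G\in S(w)\subset\mc K(w)$.
\item If $c$ vanishes at $\eps=0$, the term \eqref{term} belongs to $\mc K(\eps w)$.
\item By \eqref{Y} and $\pl_\rho c=-\eps\pl_\eps c$, the operator $\Y-k-\eps^{-1}X_t$ maps $\mc K(w)$ to itself, for any killing rate $k$.
\end{itemize}

\begin{lemm}\label{solve}
For each $G\in\mc K(w)$ there is $\chi\in\mc K(\eps w)$ such that $\av\chi=0$ and
\[(\Y-k)\chi+G-\av G\in\mc K(\eps w).\]
\end{lemm}

\begin{proof}
We may assume that $G$ is the term \eqref{term}. Let $u_0:=c|_{\eps=0}\,u\in\mc K$ and
\begin{equation}\label{chi}
\chi:=\eps f\,\big(R_tu_0-\av{R_tu_0}\big).
\end{equation}
This is in $\mc K(\eps w)$ by Proposition \ref{closed}. Modulo $\mc K(\eps w)$, using \eqref{inverse},
\[(\Y-k)\chi\equiv\eps^{-1}X_t\chi=-f\,(u_0-\nu_t(u_0))\equiv-(G-\av G).\qedhere\]
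\end{proof}

A \emph{test function} is a smooth positive function $F(\rho)$ on $[\rho_*,\infty)$ such that $F\in S(F)$. Examples are $e^{a\rho}$ for $a\in\rr$, and $\sqrt\rho$. Recall the operator $\mc A$ of \eqref{generator}.

\begin{prop}\label{corrector}
Let $F$ be a test function and $k$ a killing rate. There are $F_1\in S(\eps^qF)$ and $\chi\in\mc K(\eps F)$ such that
\begin{equation}\label{averaged}
(\Y-k)(F+F_1+\chi)=\mc AF-k(F+F_1)+\mc R,\qquad\mc R\in\mc K(\eps^{q+1}F).
\end{equation}
When $\chi$ and $\mc R$ are written as sums of terms \eqref{term}, the factors $c$ and $u$ come from a finite list which does not depend on $k$, and the bounds on the factors $f$ are uniform.
\end{prop}

\begin{proof}
Let $\mc A_0:=\eps^q(\pl_\rho^2+(n-q)\pl_\rho)$, so that $\mc A=\bar\sigma\mc A_0$. Set
\[F_1:=-\Big(\int_0^t(\sigma(s)-\bar\sigma)\,ds\Big)\mc A_0F,\qquad\tilde F:=F+F_1.\]
The integral is periodic in $t$, so $F_1\in S(\eps^qF)$. Since $2q\geq q+1$,
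\begin{equation}\label{timeav}
\pl_t\tilde F+\sigma(t)\mc A_0\tilde F-\mc AF=\sigma(t)\mc A_0F_1\in S(\eps^{q+1}F).
\end{equation}

Let $G_0:=b\,\pl_\rho\tilde F\in\mc K(\eps^{2-m}F)$, which has mean zero. Given $G_j\in\mc K(\eps^{2-m+j}F)$, Lemma~\ref{solve} provides $\chi_{j+1}\in\mc K(\eps^{3-m+j}F)$ of mean zero such that
\[G_{j+1}:=(\Y-k)\chi_{j+1}+G_j-\av{G_j}\in\mc K(\eps^{3-m+j}F).\]
Let $J:=4-m\geq2$ and $\chi:=\chi_1+\dots+\chi_J\in\mc K(\eps F)$. Summing the definitions of the $G_{j+1}$, we get
\begin{equation}\label{telescope}
(\Y-k)(\tilde F+\chi)=\pl_t\tilde F-k\tilde F+\sum_{j=1}^{J-1}\av{G_j}+G_J,
\end{equation}
and $G_J\in\mc K(\eps^{q+1}F)$ because $2-m+J=q+1$.

It remains to compute the means. Since $\av{\chi_j}=0$ and $k$ does not depend on $z$, the identity \eqref{liouville} gives, for $j\geq 1$,
\[\av{G_j}=\av{\Y\chi_j}=e^{-n\rho}\pl_\rho\big(e^{n\rho}\av{b\chi_j}\big)\in S(\eps^{q+j-1}F).\]
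For $j\geq2$ this is in $S(\eps^{q+1}F)$. For $j=1$, \eqref{chi} reads
\[\chi_1=\eps^{3-m}\pl_\rho\tilde F\,\big(R_t\beta_t-\av{R_t\beta_t}\big).\]
As $\av\beta=0$, we obtain $\av{b\chi_1}=\eps^q\pl_\rho\tilde F\,\av{\beta R_t\beta_t}$. The last factor is a smooth coefficient, equal to $\sigma(t)$ at $\eps=0$. Therefore
\[\av{G_1}-\sigma(t)\mc A_0\tilde F\in S(\eps^{q+1}F).\]
With \eqref{timeav} and \eqref{telescope}, this proves \eqref{averaged}.

The construction has finitely many steps, and $k$ enters only through multiplication of the factors $f$ by $k$ and its derivatives. This gives the last assertion.
\end{proof}

\subsection{The averaged inequality}
The next statement takes the place of Dynkin's formula. It involves only ordinary functions of $\rho$.

\begin{prop}\label{dynkin}
Let $F$ be a test function and $\gamma:=\sup|F'/F|$. Take $D>\gamma+1$ and $K:=4(B\gamma+1)$. Let $k$ be a killing rate such that $k\geq K$ for $\rho\leq\rho_0$. If $\rho_0$ exceeds a uniform constant, there is a locally Lipschitz function $\F$ on $[0,\infty)$ such that
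\begin{gather}
\tfrac12\E_t[F]\leq\F(t)\leq2\,\E_t[F],\label{comparable}\\
\F'(t)\leq\E_t\big[\mc AF+C\eps^{q+1}F-\tfrac14kF\big]\quad\text{for almost all }t,\label{inequality}
\end{gather}
where $C$ is uniform.
\end{prop}

\begin{proof}
Let $G:=F+F_1+\chi$ be given by Proposition \ref{corrector}, and set $\F(t):=\mu_t(G^e)$. Since $D>\gamma+1$ and $|\dot\rho|\leq B$, the quantity $\E_t[F/\eps]$ is locally bounded in $t$.

Apply Proposition \ref{pairing} to the finitely many elements of $\mc K$ which occur. For each of the expressions $G'\in\mc K(w)$ considered below, it gives $|\mu_t(G'^e)|\leq C\,\E_t[w]$ with $C$ uniform. In particular $|\F(t)-\E_t[F]|\leq C\,\E_t[\eps F]$. Since $\eps^e\leq e^{1-\rho_0}$, this proves \eqref{comparable} for large $\rho_0$.

The measure $\mu_t$ is smooth. So for $\zeta\in C_c^\infty(\rr)$ equal to $1$ near $0$, and $\zeta_L(\rho):=\zeta(\rho/L)$,
\[\pl_t\,\mu_t(\zeta_LG^e)=\mu_t\big((\Y^e-k^e)(\zeta_LG^e)\big).\]
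Integrate in $t$ and let $L\to\infty$, using \eqref{pair} and dominated convergence. We find that $\F$ is locally Lipschitz, with $\F'=\mu_t((\Y^e-k^e)G^e)$. By \eqref{extension} and \eqref{averaged},
\[\F'=\E_t[\mc AF-k(F+F_1)]+\mu_t(\mc R^e)+\mu_t\big((\hat\rho'-1)(b\,\pl_\rho G)^e\big).\]
For large $\rho_0$ we have $F+F_1\geq F/2$ on $[\rho_0-1,\infty)$. The second term is at most $C\,\E_t[\eps^{q+1}F]$. In the third term, $\hat\rho'-1$ is supported in $\{\rho\leq\rho_0\}$ and bounded by $1$, and $b\,\pl_\rho G-bF'\in\mc K(\eps F)$. By \eqref{pair}, this term is at most
\[(B\gamma+Ce^{-\rho_0})\int_{\rho\leq\rho_0}F^e\,d\mu_t\leq\frac K4\int_{\rho\leq\rho_0}F^e\,d\mu_t\leq\frac14\E_t[kF].\]
This proves \eqref{inequality}.
\end{proof}

\section{Escape and recurrence}\label{sec:final}

Fix a smooth function $\theta_0:\rr\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Unless stated otherwise, we use the killing rate
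\[k_0(\rho):=K\theta_0(\rho-\rho_0),\]
with $K$ and $D$ chosen as in Proposition \ref{dynkin}. Its derivatives are bounded independently of $\rho_0$.

Let $\mc G(\rho_0)$ be the set of initial conditions whose orbit stays in $\{\rho\geq\rho_0+2\}$ for all $t\geq0$. On this set the true and the extended motions agree, and $k_0$ vanishes along the orbit. We shall use two elementary remarks.

(i) If $\liminf\rho(t)>\rho_0+2$, the orbit is in $\mc G(\rho_0)$ at some integer time. The system is periodic, and its time $1$ map preserves the Liouville measure, which has the same null sets as $\mu_0$ in $\{\rho\geq\rho_0\}$. So a property of the behavior as $t\to+\infty$ which holds $\mu_0$-almost everywhere on $\mc G(\rho_0)$ holds for almost every such orbit. In particular it holds almost everywhere on $\mc E$, whatever the value of $\rho_0$.

(ii) If $w>0$ is continuous on $[\rho_*,\infty)$ and an orbit in $\{\rho\geq\rho_*\}$ satisfies $\int_0^\infty w(\rho(t))\,dt<\infty$, then $\rho(t)\to\infty$. This is because $|\dot\rho|\leq B$.

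\subsection{The case $n\leq q$}
\begin{proof}[Proof of 2) in Theorem \ref{main}]
Take $F=\sqrt\rho$. Since $n\leq q$, we have $\mc AF\leq-\frac14\bar\sigma\eps^q\rho^{-3/2}$, and $\bar\sigma>0$ by Proposition \ref{positive}. For large $\rho_0$, \eqref{inequality} therefore gives
\[\F'(t)\leq-\tfrac18\bar\sigma\,\E_t[\eps^q\rho^{-3/2}].\]
By \eqref{comparable}, both $\int_0^\infty\E_t[\eps^q\rho^{-3/2}]\,dt$ and $\sup_t\E_t[\sqrt\rho\,]$ are finite. By the first bound and (ii), $\rho(t)\to\infty$ almost everywhere on $\mc G(\rho_0)$. By the second bound and Fatou's lemma, $\liminf\rho(t)<\infty$ almost everywhere on $\mc G(\rho_0)$. So $\mc G(\rho_0)$ has measure zero, and we conclude by (i).
\end{proof}

\subsection{The case $n>q$}
\begin{proof}[Proof of 1) in Theorem \ref{main}]
Let $0<\kappa<n-q$ and $F=e^{-\kappa\rho}=\eps^\kappa$. Then
\[\mc AF=-2c_0\eps^qF,\qquad c_0:=\tfrac12\bar\sigma\kappa(n-q-\kappa)>0.\]
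For large $\rho_0$, \eqref{inequality} becomes
\begin{equation}\label{super}
\F'(t)\leq-\E_t\big[c_0\eps^qF+\tfrac14kF\big].
\end{equation}

\emph{Step 1: most fast orbits escape.} Take $k=k_0$ and fix $\rho_0$. Constants may now depend on $\rho_0$, but not on $\bar\rho$. Since $\hat\rho\geq\rho$ and $D>\kappa$, we have $\F(0)\leq Ce^{-\kappa\bar\rho}$. Hence
\begin{equation}\label{green}
\int_0^\infty\E_t[\eps^{q+\kappa}]\,dt+\int_0^\infty\E_t[k_0F]\,dt\leq Ce^{-\kappa\bar\rho}.
\end{equation}
Let $\mc I:=\int_0^\infty k_0(\rho(t))\,dt$. As $F$ is bounded below on $\supp k_0$, \eqref{green} gives
\[\int(1-e^{-\mc I})\,d\mu_0=\int_0^\infty\E_t[k_0]\,dt\leq Ce^{-\kappa\bar\rho},\qquad\text{so}\qquad\mu_0\{\mc I\geq K/B\}\leq Ce^{-\kappa\bar\rho}.\]

An orbit which reaches $\{\rho\leq\rho_0\}$ then stays in $\{\rho\leq\rho_0+1\}$ for a time at least $1/B$, so it has $\mc I\geq K/B$. The orbits with $\mc I<K/B$ are therefore true orbits. By \eqref{green}, almost all of them satisfy $\int_0^\infty e^{-(q+\kappa)\rho(t)}dt<\infty$, and so they escape by (ii).

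For large $R$, choose $\bar\rho=\log R$. The set $A_R$ lies in $\{|\rho-\bar\rho|\leq C\}$, and on $A_R$ we have $\Vol/\Vol(A_R)\leq C\mu_0$. This proves \eqref{most} for large $R$, and thus for $R\geq1$ after increasing $C$.

Since $\mc I=0$ on $\mc G(\rho_0)$, remark (i) also shows that almost every orbit with $\liminf\rho(t)>\rho_0+2$ escapes. We define $R_0$ from this $\rho_0$, for one fixed $\kappa$. It remains to prove \eqref{rate} almost everywhere on $\mc E$. From now on $\bar\rho$ is fixed.

\emph{Step 2: lower bound on the speed.} Let $0<a<a'<1/q$. For $S\geq1$ we take $k=k_0+k_1$, where
\[k_1(t,\rho):=(1-\theta_0(t-S))\,\theta_0\big(\rho-a\log(1+t)\big).\]
The derivatives of $k$ are bounded independently of $S$ and $\rho_0$. So \eqref{comparable} and \eqref{super} hold for some $\rho_0$ which does not depend on $S$. With $\vartheta(t):=(1+t)^{a'\kappa}$, they give
\[(\vartheta\F)'+\tfrac14\vartheta\,\E_t[k_1F]\leq\vartheta\,\E_t\Big[\Big(\frac{2a'\kappa}{1+t}-c_0\eps^q\Big)\eps^\kappa\Big].\]
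The last integrand is positive only where $\eps^q\leq C/(1+t)$. The right hand side is thus at most $C(1+t)^{-1-\kappa(1/q-a')}$, which is integrable. It follows that $\int_0^\infty\vartheta\,\E_t[k_1F]\,dt\leq C$ with $C$ independent of $S$.

On $\supp k_1$ we have $t\geq S$ and $\rho\leq a\log(1+t)+2$, so that $\vartheta F\geq e^{-2\kappa}S^{(a'-a)\kappa}$. Let $\mc I_1:=\int_0^\infty k_1(t,\rho(t))\,dt$ on $\mc G(\rho_0)$. As $k_0$ vanishes along these orbits,
\[\int_{\mc G(\rho_0)}(1-e^{-\mc I_1})\,d\mu_0\leq\int_0^\infty\E_t[k_1]\,dt\leq CS^{-(a'-a)\kappa}.\]
If $\rho(t)\leq a\log(1+t)$ for some $t\geq S+2$, then $k_1=1$ along the orbit during $[t,t+1/B]$, and $\mc I_1\geq1/B$. Letting $S\to\infty$, we see that almost every orbit in $\mc G(\rho_0)$ satisfies $\rho(t)>a\log(1+t)$ for all large $t$. We apply (i) and let $a\to1/q$ along a sequence. This gives $\liminf\rho(t)/\log t\geq1/q$ almost everywhere on $\mc E$.

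\emph{Step 3: upper bound on the speed.} Let $\delta>0$ and $l>\max(q,1/\delta)$. We apply Proposition \ref{dynkin} to the test function $F=e^{l\rho}$ with $k=k_0$, for the corresponding $K$, $D$ and $\rho_0$. Since $\mu_t$ has mass at most $1$, H\"older's inequality gives
\[\F'\leq C\,\E_t[F^{1-q/l}]\leq C\,\F^{1-q/l}.\]
Hence $\E_t[F]\leq C(1+t)^{l/q}$. For integers $j\geq1$, Markov's inequality then gives
\[\mu_0\big(\mc G(\rho_0)\cap\{\rho(j)\geq(1/q+\delta)\log j\}\big)\leq Cj^{-l\delta},\]
which is summable. By the Borel--Cantelli lemma, the bound $|\dot\rho|\leq B$ and (i), we get $\limsup\rho(t)/\log t\leq1/q+\delta$ almost everywhere on $\mc E$. Since $\delta$ is arbitrary and $\log|\dot x|=\rho+O(1)$, this completes the proof of \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{metric} and \ref{potential}]
Negatively curved metrics are Anosov, so Theorem \ref{potential} is the case $m=0$, $q=5$ of Theorem \ref{main}.

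For Theorem \ref{metric} we check that the system has order $2$. Otherwise there is a smooth function $c_1(t)>0$ such that the metrics $c_1(t)g_t$ all have the same marked length spectrum. By the theorem of Guillemin--Kazhdan \cite{GuKa} for $n=2$ and of Croke--Sharafutdinov \cite{CrSh} in general, a smooth family of negatively curved metrics with constant marked length spectrum consists of isometric metrics. The $g_t$ would then all be homothetic. So Theorem \ref{main} applies with $m=2$ and $q=1$.
\end{proof}

\end{document}
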